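\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\tL}{{}^t\!L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{(\mathcal P)}
\newcommand{\cA}{(\mathcal A)}
\newcommand{\cB}{(\mathcal B)}
\newcommand{\cc}{C_c^\infty}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Solvability at a singular point]{Solvability of real analytic planar vector fields at a singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all complex vector fields $L$ with real analytic coefficients in the plane for which $Lu=f$ can be solved near a zero of $L$ for every distribution $f$. The criterion consists of the Nirenberg--Treves condition $\cP$, the absence of a center, and two inequalities attached to the saddle-nodes in the reduction of the singularity. At an isolated zero, when $L\wedge\overline L\not\equiv0$, condition $\cP$ alone is equivalent to solvability for all smooth $f$ in a subspace of finite codimension. The codimension can be positive even if $L$ is elliptic off its zero.
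\end{abstract}
\maketitle

\section*{Introduction}
Let $L\not\equiv0$ be a complex vector field with real analytic coefficients near $0\in\R^2$. If $L(0)\ne0$, the local solvability of
\begin{equation}\label{eq}
Lu=f
\end{equation}
is decided by condition $\cP$ of Nirenberg and Treves \cite{NT}. We consider the case $L(0)=0$, with no restriction on the zero, which need not be isolated. We call $L$ \emph{solvable} if \eqref{eq} has a distribution solution near $0$ for every germ of a distribution $f$.

Solvability at a critical point was studied by M\"uller \cite{Mu} and Treves \cite{T1,T2,T3}, with particular attention to linear coefficients. Meziani \cite{Me} treated homogeneous fields that are nowhere parallel to the radial field. He solved \eqref{eq} for analytic or smooth $f$ under nonresonance and Diophantine hypotheses, or under compatibility conditions on $f$. His coefficients need not be analytic, but when they are polynomials the field is always resonant in his sense. For the related problem of degeneracy along a closed curve, see \cite{BM}.

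Our main result, Theorem \ref{main}, is that \emph{$L$ is solvable if and only if it satisfies $\cP$ off its zeros, is not a center, and satisfies conditions $\cA$ and $\cB$ of section 1}. These two conditions are read off after finitely many blow-ups. Condition $\cA$ is of Phragm\'en--Lindel\"of type: between two saddle-nodes that face each other, a first integral must turn through an angle at least $\pi$. Condition $\cB$ compares orders of vanishing at a saddle-node and at the singular points that follow it. Both are void when the reduction contains no saddle-node. No arithmetic condition occurs.

Conditions $\cA$ and $\cB$ have only a finite dimensional effect on smooth data. If the zero is isolated and $L\wedge\overline L\not\equiv0$, then $\cP$ holds if and only if \eqref{eq} can be solved for all $f$ in a subspace of finite codimension of the smooth germs (Theorem \ref{smooth}). We do not compute this codimension when $\cA$ or $\cB$ fails, but it can be positive. The field
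\begin{equation}\label{ex}
L=(x^2+y^2)\pa_x+\big(xy+i(x^2+y^2)^2\big)\pa_y
\end{equation}
is elliptic in $\R^2\setminus\{0\}$, and $Lu=1$ has no distribution solution near $0$.

Section 1 describes the reduction and the conditions. First integrals are constructed in section 2 and used in section 3 to prove necessity. Sections 4, 5 and 6 establish an a priori estimate for $\tL$. The two solvability theorems are proved in sections 7 and 8, and section 9 contains examples. The use of subharmonic weights in section 4 goes back to Carleman and H\"ormander \cite{Ho}, and the gluing in Lemma \ref{global} is in the spirit of the sectorial methods of \cite{MR}.

\section{Preliminaries}
Write $L=A_1\pa_{x_1}+A_2\pa_{x_2}$, let $\cZ\ni0$ be the zero set of $L$, and put
\[
J=\Im(A_1\overline{A_2}),\qquad \vartheta=A_1dx_2-A_2dx_1 .
\]
Then
\begin{equation}\label{form}
d(\phi\vartheta)=-\tL\phi\;dx_1\wedge dx_2,\qquad \vartheta\wedge\overline\vartheta=2iJ\,dx_1\wedge dx_2 .
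\end{equation}
If $J\equiv0$, we say that $L$ is \emph{essentially real}. It is then an analytic multiple of a real analytic real vector field. It is a \emph{center} if, in addition, $\cZ=\{0\}$ and all orbits near $0$ are closed. We say that $L$ satisfies $\cP$ if the Nirenberg--Treves condition holds at all points near $0$ outside $\cZ$. This means that $J$ does not change sign across any half-branch of $\{J=0\}$ to which $L$ is transversal.

A zero of a vector field is \emph{reduced} if its eigenvalues are not both $0$ and their ratio is not a positive rational number. A reduced zero has exactly two formal separatrices, which are smooth and transversal \cite{IY}.

\begin{lemma}\label{res}
There are a composition $\pi$ of blow-ups at real points, starting with $0$, and a curve $D\supset\pi^{-1}(\cZ)$ with normal crossings, with the following properties near $\pi^{-1}(0)$.
\begin{itemize}
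\item[(a)] Locally, the lift of $L$ is a Laurent monomial in the equations of $D$ times a vector field $\widetilde L$ with coprime coefficients. If $J\not\equiv0$, then $J\circ\pi$ is a monomial in these equations times a unit.
\item[(b)] Each component of $D$ is invariant under $\widetilde L$ or everywhere transversal to it. The transversal components are disjoint.
\item[(c)] The zeros of $\widetilde L$ are the crossings of invariant components, and they are reduced.
\end{itemize}
The components are analytic, except that for $J\equiv0$ some nonexceptional ones may be $C^\infty$ center manifolds.
\end{lemma}

\begin{proof}
Write $L=gL_0$, where $L_0$ has coprime coefficients. Apply, at real points only, Seidenberg's theorem \cite{Se} to $L_0$ and embedded resolution to $g\overline g$, and to $J$ if $J\not\equiv0$. Then blow up tangencies and crossings of noninvariant components. This gives everything, except that a reduced zero may lie on only one component.

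Consider the second separatrix of such a zero. If it is not real, finitely many blow-ups move it off the real surface, and the real zeros that remain are crossings. If it is real, $J\circ\pi$ vanishes on it, so $J\equiv0$ by (a). We then add it to $D$. If it diverges, we add instead a $C^\infty$ center manifold \cite[Chapter 2]{DLA}.
\end{proof}

The transversal components that do not lie over $\cZ$ are called \emph{interior curves}. Let $S$ be the image under $\pi$ of all the other components, and let $U$ be a small disc about $0$. Cutting $\pi^{-1}(U)$ along these other components gives a surface with corners whose interior is $U\setminus S$. Its boundary over $S$ consists of \emph{sides}, which meet at \emph{corners}. A side is either invariant or transversal; in the second case we call it \emph{free}. Let $h$ be a product of defining functions of the sides, and $\rho=-\log h$. Each of $h$ and $\operatorname{dist}(\cdot,S)$ is bounded by a constant times a positive power of the other. The changes of coordinates used below therefore cost only fixed powers of $h$.

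Along an invariant side $\{y=0\}$, $L$ is a multiple of
\begin{equation}\label{side}
\pa_t+b(t,y)\,y\pa_y .
\end{equation}
The side is \emph{thin} if $b(t,0)$ is real for all $t$. At a corner of two invariant sides there are coordinates $0\le x\le x_0$, $0\le y\le y_0$ such that, with $\xi=-\log x$ and $\eta=-\log y$, $L$ is a multiple of
\begin{equation}\label{corner}
\cL=\pa_\eta-a(x,y)\pa_\xi,\qquad a=\lambda x^k+O(x^{k+1})+O(y),
\end{equation}
where $\lambda\in\C\setminus\{0\}$ and $k\ge0$. The \emph{angle} of the corner is $|\arg\lambda|\in[0,\pi]$, and the corner is \emph{nodal} if its angle is $\pi$. If $k\ge1$, the corner is a \emph{saddle-node}, with \emph{weak side} $\{y=0\}$ and \emph{strong side} $\{x=0\}$. The \emph{width} of a saddle-node is
\[
\delta=2-p/k\in[-\infty,1],\qquad p=\text{order of vanishing of }\Im a(x,0).
\]
For $k=0$ we put $\delta=1$ if $\lambda\notin\R$ and $\delta=0$ otherwise. In all cases, $\delta=1$ exactly when $\lambda\notin\R$. Near a free side $\{y=0\}$, $L$ is also a multiple of $\cL=\pa_\eta-a\pa_\xi$. Here $a=O(y)$, and $\xi$ is a coordinate along the side which is logarithmic at its corners.

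A \emph{chain} is a maximal sequence of consecutive invariant sides joined at nonnodal corners with $k=0$. The \emph{corners of the chain} are these joining corners, together with the saddle-nodes whose weak side belongs to the chain. Such a saddle-node is a \emph{gate} of the chain if it is not nodal. A chain has at most two gates, one at each end. The \emph{angle of the chain} is the sum of the angles of its nonnodal corners. Our conditions are the following.
\begin{itemize}
\item[$\cA$] Every chain with two gates has angle at least $\pi$.
\item[$\cB$] If a chain has a side that is not thin, then each of its gates has positive width, and no corner of the chain has larger width than that gate.
\end{itemize}

\begin{lemma}\label{tree}
If $S=\{0\}$, the boundary passes each crossing of two exceptional components equally often from the first to the second and from the second to the first.
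\end{lemma}

\begin{proof}
The boundary is a closed curve. It defines a closed walk on the dual graph of the exceptional divisor, which is a tree.
\end{proof}

\section{First integrals}
In this section $L$ satisfies $\cP$, and the sides considered are analytic. Asymptotic notation refers to $\rho\to\infty$, and $c,C$ denote positive constants.

Integrating \eqref{side} with $y$ complex gives the first integral
\begin{equation}\label{zeta}
\zeta=\eta+\int_{t_0}^tb(t',0)\,dt'+O(y),
\end{equation}
equal to $\eta$ for $t=t_0$. By $\cP$, $J$ does not change sign in a component of $U\setminus S$. Hence the boundary of the component has a \emph{positive direction}, such that $\Im b\ge0$ on each invariant side when $t$ runs in that direction. Passing to $\overline L$ reverses it.

A \emph{Dulac map} is a function, holomorphic for $|\arg w|<\pi/4$ and $|w|$ large, with an asymptotic expansion
\[
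\sigma w+c_0+\sum_j p_j(w)e^{-\nu_jw},
\]
where $\sigma\ne0$, the $p_j$ are complex polynomials, and $0<\nu_j\uparrow\infty$. Those with $\sigma>0$ can be composed and inverted, on slightly smaller sectors. Two choices of $\zeta$ on one side differ by such a map. So do the functions $\zeta$ of the two separatrices of a holomorphic saddle ($k=0$, $\lambda>0$). This is the theorem of Dulac and Ilyashenko \cite[\S24]{IY}; for complex coefficients see \cite{PRT,PRRS}.

\begin{lemma}\label{local}
At a corner \eqref{corner} there is a first integral
\begin{equation}\label{W}
W=\eta+\gamma(x)+O(yx^{-k}),\qquad \pa_\xi\gamma=1/a(x,0),
\end{equation}
where the remainder may be differentiated in $\xi$ and $\eta$. Along $\{y=0\}$, and along $\{x=0\}$ if $k=0$, $W$ is a Dulac map of $\zeta$.

If $\{x=0\}$ is a strong side, or an invariant side meeting a free side $\{y=0\}$, then its first integral extends to $\eta\le K\xi$ for every $K$, with $\zeta=\xi+O(1)$.
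\end{lemma}

\begin{proof}
If $k=0$ and $\lambda>0$, integrate $d\eta/d\xi=-1/a$ up to $x=x_0$, and let $W$ be the final value of $\eta$. Since $|y|$ decreases exponentially along the path, \eqref{W} follows. If $k=0$ and $\lambda\notin\R^+$, Poincar\'e's theorem gives linearizing coordinates $X,Y$, equal to $x,y$ times units. Take $W=-\log Y-\lambda^{-1}\log X$.

If $k\ge1$, we use the sectorial normalization theorem of Hukuhara, Kimura and Matuda \cite{HKM,MR}. In suitable coordinates $X,Y$ of the same kind, it gives a first integral $H=\varphi(X,Y)X^\nu e^{-c_1/X^k}$, with $\nu,c_1\in\C$. Here $\varphi$ is holomorphic on the product of a sector about $\R^+$ and a disc, and $\varphi\to Y$ as $X\to0$. On the leaf $Y=0$, $H$ is a constant $H_0$. Put $W=-\log(H-H_0)$. Then $W-\eta$ is holomorphic in $y$ and is $O(x^{-k})$, which gives \eqref{W}. In all cases the derivatives are estimated by Cauchy's inequalities, and $e^{-W}$ is a convergent power series in $e^{-\zeta}$ along $\{y=0\}$.

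For the last assertion, integrate $d\xi/d\eta=-a=O(|x|+y)$ back to $y=y_0$.
\end{proof}

Put $\gamma_0=\xi/\lambda$ if $k=0$, and $\gamma_0=x^{-k}/(k\lambda)$ if $k\ge1$. To a chain we attach a model $\ell$ for its first integrals. It equals $\sigma\eta$ along a side $\{y=0\}$. It equals $\sigma\xi$ at an end of the kind described in the last assertion of Lemma \ref{local}, and $\sigma(\eta+\gamma_0)$ in the other corners that the chain meets. The constants $\sigma\ne0$ are chosen so that these expressions agree up to $O(1)$ on overlaps. When a nonnodal corner of the chain is crossed in the positive direction, $\arg\ell$ increases by its angle, because $\Im\gamma$ is monotone like $\Im\int b\,dt$.

The \emph{region} $V$ of the chain is a neighborhood of its sides and joining corners, together with the following parts of the corners at its ends:
\begin{equation}\label{ends}
\begin{array}{ll}
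\eta\ge6k\xi&\text{at a gate},\\
\eta\le K\xi&\text{at an end where }\ell=\sigma\xi,\\
\ell/\sigma\ge\ep\rho&\text{at any other nodal end}.
\end{array}
\end{equation}
The constants $K$ (large) and $\ep$ (small) will be chosen later. In a gate, $\rho\asymp\eta$ and $|\ell|\asymp\eta+x^{-k}$. In the rest of $V$, $|\ell|\asymp\rho$.

At a gate, define $\Gamma$ by $\Gamma(\gamma_0(x))=\gamma(x)$. Since $\gamma$ is a meromorphic function plus a multiple of $\log x$, we have $\Gamma(w)=w+O(|w|^{1-c})$ in every sector. Hence, in the gate,
\begin{equation}\label{straight}
\Gamma^{-1}(W)=\gamma_0+\eta\,(1+o(1)).
\end{equation}

\begin{lemma}\label{global}
Consider a chain of angle $\alpha$ that is not a closed curve, normalized so that $0\le\arg\ell\le\alpha$. There is a first integral $Z=\ell(1+o(1))$ in $V$. Each of its derivatives is $O(h^{-C})$ for some $C$, and $|dZ|\ge h^C$. In an initial gate of positive angle, $|Z|\arg Z\asymp\eta$. In a final gate of positive angle, $|Z|(\alpha-\arg Z)\asymp\eta$.
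\end{lemma}

\begin{proof}
The nonnodal corners of positive angle divide the chain into blocks. Composition with Dulac maps gives a first integral $W_B=\ell+O(|\ell|^{1-c})$ on each block $B$. This settles the case $\alpha=0$.

In a corner of positive angle, use the first integral $w=\sigma W$, or $w=\sigma\Gamma^{-1}(W)$ if the corner is a gate. For an adjacent block $B$ we have $W_B=F(w)$, where $F(w)=w+O(|w|^{1-c})$ is holomorphic in a sector about the ray of $B$. Join the two by $w+\chi(\arg w)(F(w)-w)$, where $\chi$ is a cutoff equal to $1$ near that ray. We obtain a function $Q$ on $V$ with $LQ+\mu(Q)L\overline Q=0$. The function $\mu$ is supported in finitely many disjoint closed sectors inside $0<\arg w<\alpha$, and $|\mu|+|w||d\mu|=O(|w|^{-c})$.

Transport the Beltrami coefficient $\mu$ by $z=w^{-\pi/\alpha}$ and reflect it in the real axis. The result is H\"older continuous and vanishes at $z=0$. The Beltrami equation thus has a solution which is a $C^1$ diffeomorphism near $0$, is tangent to the identity, and commutes with conjugation \cite[Chapter 15]{AIM}. Let $\Psi$ be this map in the variable $w$. It is conformal near the two edges of the sector, preserves them, and changes distances to them by bounded factors. Then $Z=\Psi(Q)$ is a first integral, and the assertions about gates follow from \eqref{straight}. Locally $Z$ is a holomorphic function of $w$ or $W_B$, asymptotic to the identity in a sector. This gives the bounds on its derivatives.
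\end{proof}

Gates of angle $0$ require finer information. Suppose a chain begins with such a gate, of width $\delta$. Continue its first integral $W$ along the chain, as long as $|\arg W|$ stays small, and take $Z=\Gamma^{-1}(W)$. Define $R>0$ by $\Re\Gamma(R)=\Re W$. Since $\Gamma'\to1$,
\begin{equation}\label{B}
|Z|\asymp R,\qquad \Im Z=(1+o(1))B,\qquad B:=\Im W-\Im\Gamma(R).
\end{equation}
From $\Gamma'(\gamma_0)=\lambda x^k/a(x,0)$ and the choice of direction we get $-\Im\Gamma'(t)\asymp t^{\delta-1}$ for large real $t$. This is read as $0$ if $\delta=-\infty$. In the gate, $\eta\ge6k\xi$ implies $yx^{-k}=O(R^{-2})$, and so
\begin{equation}\label{Bgate}
B=-\int_{\gamma_0}^R\Im\Gamma'(t)\,dt+O(R^{-2}),\qquad R-\gamma_0\asymp\eta .
\end{equation}

\begin{lemma}\label{thin}
Suppose that $J\not\equiv0$ and that a chain has exactly one gate and only thin sides. There is a first integral $W_1$ in $V$ with $\Im W_1>0$, such that $-\log\Im W_1$ is comparable to $\eta$ in the gate and to $|\ell|$ elsewhere.
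\end{lemma}

\begin{proof}
The chain has angle $0$. Continue to $V$ the first integral $W$ that equals $\eta$ on the edge $x=x_0$ of the gate. In each corner $dW=W_\xi(d\xi+a\,d\eta)$, and $\arg W_\xi$ is close to $0$ or $\pi$. Along a level curve of $\Re W$ we thus have
\[
d\Im W=\frac{\Im a}{\Re(1/W_\xi)}\,d\eta .
\]
In the gate, $\Im a$ is a unit times $x^jy^q$ with $q\ge1$, and $|W_\xi|\asymp x^{-k}$. Follow the level curve, with $\eta$ and $x$ increasing, up to $x=x_0$. We find $0\le\pm\Im W\le Cy^{1/2}$ with a fixed sign. Also $|\Im W|\ge y^C$, unless $\eta$ increases by less than $1$ on the way, in which case $\Re W\le\eta+1$.

In the rest of $V$, thinness gives $\Im a,\Im b=O(e^{-c|\ell|})$. The level curves have length $O(|\ell|)$ in logarithmic coordinates, and $W_\xi=O(|\ell|)$. So $\Im W=O(e^{-2c'\Re W})$ there, with $c'>0$ independent of $K$ and $\ep$. Take $W_1=\pm W+ie^{-c'W}$.
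\end{proof}

\section{Necessary conditions}
We write $\|\cdot\|_N$ for the $C^N$ norm and $\|\cdot\|$ for the $L^2$ norm in $\R^2$.

\begin{theorem}\label{nec}
If $L$ is solvable, then it satisfies $\cP$, $\cA$ and $\cB$, and is not a center.
\end{theorem}

\begin{proof}
If $\cP$ fails, there are points $p_n\to0$ and smooth functions $f_n$, with disjoint supports, such that $Lu=f_n$ has no solution near $p_n$ \cite{NT}. If $L$ is a center, there are nonzero test functions $\phi_n\in\ker\tL$ with disjoint supports shrinking to $0$, and we put $f_n=\overline{\phi_n}$. In both cases \eqref{eq} has no solution for a smooth sum $f=\sum c_nf_n$ with all $c_n\ne0$.

Now assume that $\cP$ holds and that $\cA$ or $\cB$ fails. We shall find $s$ with the following property: for every $N$ and every neighborhood of $0$, there is a family of test functions $\phi$ supported in it, with $\|\tL\phi\|_N$ bounded and $\|\phi\|_s$ unbounded. This suffices. Indeed, we can then choose $\phi_n$ with supports shrinking to $0$, such that $\|\tL\phi_n\|_n\to0$ and $\|\phi_n\|_s\to\infty$. By the Banach--Steinhaus theorem, $\langle f,\phi_n\rangle$ is unbounded for some distribution $f$, whereas $\langle u,\tL\phi_n\rangle\to0$ for every $u$.

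The families have the form $\phi\vartheta=\chi\,G(Z)\,dZ$, so that $d(\phi\vartheta)=G(Z)\,d\chi\wedge dZ$. The cutoff $\chi$ vanishes for $|Z|\le R_0$, where $R_0$ is large. In a gate it passes from $0$ to $1$ in the strip $0\le\eta-6k\xi\le1$. In this strip $1/h$ is bounded by a power of $|Z|$.

\emph{Failure of $\cA$.} Take a chain with two gates and angle $\alpha<\pi$. Its sides are exceptional. Rotate $Z$ so that $|\arg Z|\le\alpha/2+o(1)$, choose $\beta>1$ with $\alpha\beta<\pi$, and set
\[
G=Z^{-n}\exp(-\varepsilon Z^\beta),\qquad 0<\varepsilon<1 .
\]
Since $|Z|\ge c\rho$, the function $\phi$ is smooth and flat on $S$. The support of $d\chi$ consists of the two strips and a compact subset of $U\setminus S$. So $\|\tL\phi\|_N$ is bounded uniformly in $\varepsilon$ if $n$ is large. On a transversal to a side, the limit of $|\phi|$ as $\varepsilon\to0$ is at least $c\rho^{-n}h^C$. But $|\phi|\le C_s\|\phi\|_s\operatorname{dist}(\cdot,S)^s$. Hence $\|\phi\|_s$ is unbounded, for an $s$ independent of $n$ and $R_0$.

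\emph{Failure of $\cB$.} The offending gate has width $\delta<1$, hence angle $0$, and we may assume that the chain begins with it. Use the notation \eqref{B} and put $\beta=\min(2-\delta,3)$. We first find a zone across $V$, as close to $\pi^{-1}(0)$ as we wish, in which
\begin{equation}\label{far}
\rho\asymp R,\qquad R^{\beta-2}B\to+\infty ,
\end{equation}
and such that $|\arg Z|<\pi/10$ from the gate up to this zone.

If $\delta>0$, take the first corner of the chain with width $\delta'>\delta$. The corners before it have angle $0$. In this corner, in the zone $c\eta\le|\gamma_0|\le2c\eta$ with $c$ small, \eqref{W} gives $B\asymp R^{\delta'}$. If $\delta=0$, then $B\asymp\log R$ along any compact piece of the weak side of the gate. If $\delta<0$, consider the limit of $B$ along transversals to the sides. It tends to $0$ at the gate. By \eqref{zeta} and \eqref{W}, it is constant on thin sides, continuous across corners of angle $0$, and strictly increasing on the first side that is not thin. Any compact piece of that side gives \eqref{far}.

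Let $\chi$ return to $0$ in this zone, and set
\[
G=Z^{-n}\exp(iZ^\beta-\varepsilon Z^4).
\]
Again $\phi$ is flat on $S$. By \eqref{far}, $G$ and its derivatives are $O(h^m)$ in the zone for every $m$, uniformly in $\varepsilon$. By \eqref{Bgate}, $|\Im Z^\beta|\le C\eta$ in the part $6k\xi\le\eta\le x^{-k}$ of the gate. In the strip this bound is $O(\log|Z|)$, so $\|\tL\phi\|_N$ is bounded if $n$ is large. On the curve $\eta=x^{-k}$ it shows that the limit of $|\phi|$ is at least $c\rho^{-n}h^C$. We conclude as before.
\end{proof}

\section{Estimates when $L$ satisfies condition $\cP$}
A seminorm of $\phi$ is said to be \emph{controlled} if it is at most $C\|\tL\phi\|_N$ for some $C$ and $N$. In sections 4--6, $\phi$ ranges over $\cc(U\setminus S)$. By Taylor's formula, $\sup h^{-s}|\pa^j\,\tL\phi|$ is then controlled for all $s$ and $j$. In this section $J\not\equiv0$ and $\cP$ holds.

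\begin{lemma}\label{fold}
There is $m$ such that, for every $s$,
\[
\|h^{m-s}\phi\|\le C_s\big(\||J|^{1/2}h^{-s}\phi\|+\|h^{-m-s}\,\tL\phi\|\big).
\]
If $\|h^{-s}\phi\|$ is controlled for every $s$, then $\|\phi\|_j$ is controlled for every $j$.
\end{lemma}

\begin{proof}
Outside a neighborhood of the interior curves we have $|J|\ge ch^C$. There the inequality is clear, and the second assertion follows from elliptic estimates on discs whose radii are a power of $h$.

Near an interior curve $\{t=0\}$, which ends on the side $\{x=0\}$, we may write $\widetilde L=\pa_t+ib\pa_x$, with $b$ real, of one sign, and $O(x)$. The Nirenberg--Treves estimate \cite[Chapter IV]{BCH} gives $\|v\|_{L^2}\le C\varepsilon\|\widetilde Lv\|_{L^2}$ for test functions supported in $|t|<\varepsilon$. For small $\varepsilon$ it absorbs bounded terms of order zero. It therefore holds for the transpose, with any weight $x^{-s}$, and for the system of $x$-derivatives up to a given order. The $t$-derivatives are given by the equation. Apply this to $\phi$ times a cutoff in $t$. The error terms lie in the region already treated.
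\end{proof}

\begin{proposition}\label{base}
There is $m$ such that $\|h^m\phi\|\le C\|h^{-m}\,\tL\phi\|$.
\end{proposition}

\begin{proof}
We may suppose that $\omega=\phi\vartheta$ is supported in one component $\Omega$ of $U\setminus S$. Take $m$ from Lemma \ref{fold}. Hardy's inequality at the sides and Poincar\'e's inequality give $m'\ge m$ such that
\[
\inf_{c\in\C}\|h^{m'}(v-c)\|_{L^2(\Omega)}\le C\|h^mdv\|_{L^2(\Omega)},\qquad v\in C^\infty(\R^2).
\]
Since $\int d\omega=0$, it follows that $|\int v\,d\omega|\le C\|h^{-m'}\,\tL\phi\|\,\|h^mdv\|_{L^2(\Omega)}$. By the Hahn--Banach theorem there is a one-form $\beta$, vanishing outside $\Omega$, with
\[
d\beta=d\omega\ \text{ in }\R^2,\qquad \|h^{-m}\beta\|\le C\|h^{-m'}\,\tL\phi\|.
\]
The form $\omega-\beta$ is closed and square integrable in $\R^2$, so $\int(\omega-\beta)\wedge\overline{(\omega-\beta)}=0$ by Plancherel's formula. As $J$ has one sign in $\Omega$, \eqref{form} gives
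\[
\||J|^{1/2}\phi\|^2\le C\|h^m\phi\|\,\|h^{-m}\beta\|+C\|\beta\|^2 .
\]
Combine this with Lemma \ref{fold} for $s=0$, and replace $m$ by $m'$.
\end{proof}

We now have to replace $h^m$ by arbitrarily negative powers of $h$. A real function $\psi$ on an open subset of $U\setminus S$ is a \emph{weight} if there is $m$ such that, for all large $s$ and all $\phi$ supported in that set,
\begin{equation}\label{carl}
\|h^me^{s\psi}\phi\|\le C_s\|h^{-m}e^{s\psi}\,\tL\phi\|.
\end{equation}

\begin{lemma}\label{weights}
{\rm(a)} If $F$ and $W$ are first integrals and $\Im W>0$, then $\Re F$ and $\Re F-\log\Im W$ are weights.

{\rm(b)} The function $\eta$ is a weight near a nodal corner, and near a closed free side $\{y=0\}$.
\end{lemma}

\begin{proof}
(a) Multiplication by a first integral commutes with $\tL$. Apply Proposition \ref{base} to $e^{sF}\phi$. For the second weight, apply it to $e^{sF+i\tau W}\phi$, square, and integrate against $\tau^{2s-1}d\tau$ on $(0,\infty)$.

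(b) Write $a=a_1+ia_2$, $X=\Re\cL$ and $\phi\vartheta=v\,(d\xi+a\,d\eta)$. The operator $\tL$ becomes $\cL-\pa_\xi a$ acting on $v$. Take $\psi=\eta+My$, so that $\cL\psi=1-My$. Put $v_1=e^{s\psi}v$ and $X_1=(1-My)X$. Then
\[
|(\cL-s\cL\psi)v_1|^2-|(\overline\cL+s\cL\psi)v_1|^2=|\cL v_1|^2-|\overline\cL v_1|^2-2sX_1|v_1|^2 .
\]
After division by $|a_2|$, the difference $|\cL v_1|^2-|\overline\cL v_1|^2$ is a constant times the Jacobian of $v_1$, whose integral vanishes. Hence
\begin{equation}\label{boch}
\int e^{2s\psi}\frac{|\cL v|^2}{|a_2|}\,d\xi d\eta\ge2s\int e^{2s\psi}\frac{E\,|v|^2}{|a_2|}\,d\xi d\eta ,
\end{equation}
where $E=My-(1-My)(\pa_\xi a_1+X\log|a_2|)$.

At a nodal corner, $\lambda<0$ and $a_2$ is a unit times $x^jy^q$, where $q\ge1$ or $j>k$. Thus
\[
-\pa_\xi a_1-X\log|a_2|=q+(j-k)|\lambda|x^k+O(x^{k+1}+y).
\]
For $M$ large, $E\ge c(x^k+y)$ near the corner, while $\pa_\xi a=O(x^k+y)$. Near a free side, $E=q+O(y)$ with $q\ge1$, and $\pa_\xi a=O(y)$. In both cases \eqref{boch} absorbs the term $\pa_\xi a$ for large $s$. This gives \eqref{carl}, since $\psi-\eta$ is bounded.
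\end{proof}

\begin{theorem}\label{open}
Suppose that $J\not\equiv0$, that $\cP$, $\cA$ and $\cB$ hold, and that no chain is a closed curve. Then $\|\phi\|_j$ is controlled for every $j$.
\end{theorem}

\begin{proof}
We construct finitely many weights $\psi_i$ and cutoffs $0\le\chi_i\le1$, supported in their domains, with $d\chi_i=O(h^{-C})$. The function $\psi=\max\{\psi_i:\chi_i=1\}$ is to satisfy, for large $\rho$,
\begin{equation}\label{patch}
\psi\asymp\rho,\qquad \psi_i\le\psi-c\rho\quad\text{where }0<\chi_i<1 .
\end{equation}
Granting this, apply \eqref{carl} to $\chi_i\phi$, cut off to large $\rho$, and sum. We get
\[
\|h^me^{s\psi}\phi\|\le C_s\big(\|h^{-m}e^{s\psi}\,\tL\phi\|+\|h^{cs-C}e^{s\psi}\phi\|+\|h^m\phi\|\big).
\]
For large $s$ the middle term is absorbed where $h$ is small. What remains is controlled by Proposition \ref{base}. Lemma \ref{fold} then gives the theorem.

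\emph{Step 1: one chain.} If a chain has a gate of angle $0$, then $\cB$ shows that its angle is $0$, and $\cA$ that it has no other gate. There are therefore three cases.

(i) There is a gate and all sides are thin. Take the weight $-\log\Im W_1$ of Lemma \ref{thin}.

(ii) There is one gate, of width $0<\delta<1$, and no corner of the chain is wider. With the notation \eqref{B}, take $\Im Z^{2-\delta}\asymp R^{1-\delta}B$. By \eqref{Bgate} and $\delta>0$, we have $B\asymp\eta R^{\delta-1}$ in the gate. Beyond the gate $\Im W$ is bounded, so $B\asymp R^\delta$. The only exception is a final nodal saddle-node of the chain. Its width is at most $\delta$, so $cR^\delta\le B\le C\eta^\delta$ there.

(iii) All gates, if any, have positive angle. Take $Z$ from Lemma \ref{global}, with $\theta=\arg Z$. If there are two gates and $\alpha=\pi$, take the weight $\Im Z$. Otherwise put $\Phi=|Z|H(\theta)$, where
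\[
H(\theta)=1,\qquad H(\theta)=\theta,\qquad\text{or}\qquad H(\theta)=\sin(\pi\theta/\alpha),
\]
according as there is no gate, one gate (placed at $\theta=0$), or two gates. In the last case $\alpha>\pi$ by $\cA$. So in each case $H''+H>0$ wherever $H>0$.

For $\theta_0\in[0,\alpha]$, the real linear function of $Z$ tangent to $\Phi$ along $\theta=\theta_0$ is a weight. Fix a small $\varepsilon$, and cut this weight off in $\varepsilon\le|\theta-\theta_0|\le2\varepsilon$. It is at most $\Phi$ on the support of the cutoff, and at most $\Phi-2c|Z|$ where the cutoff varies. Let $\theta_0$ run through a sufficiently fine finite set containing $0$ and $\alpha$. The maximum of the weights is then at least $\Phi-c|Z|$ and at least $\Phi/2$. So the angular cutoffs satisfy \eqref{patch}.

In all three cases the maximum $\psi_V$ of the weights of the chain is comparable to $\eta$ in the gates and to $|\ell|$ elsewhere. In a nodal saddle-node in case (ii) the upper bound is only $C|\ell|^{1-\delta}\eta^\delta$. For large $\rho$ the constants do not depend on $K$ and $\ep$. If the chain has a gate, subtract a large multiple of $\log|Z|$ from all its weights. They remain weights by Lemma \ref{weights}. Now $\psi_V\le0$ in the strips $0\le\eta-6k\xi\le1$, and $\psi_V\ge c\eta-C\xi$ in the gates.

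\emph{Step 2: the ends.} Cut off the weights of each chain along the edges \eqref{ends}. Add the weight $\eta$ near each free side, and the weight $\ep_1\eta$ near each nodal corner, with cutoffs that are smooth up to the boundary. These cutoffs vary only along sides of chains, where $\psi_V\asymp\rho$. They satisfy \eqref{patch} if $\ep_1$ is small.

Next choose $K$ large. Near $\eta=K\xi$, the weights of the chain containing $\{x=0\}$ are $O(\xi)$. They are dominated by the weight on the other side, which is at least $c\eta-C\xi$. In turn, since their maximum is at least $c\xi$, they dominate the weights that are cut off near $\eta=6k\xi$ in a gate. Finally choose $\ep$ small. Where $\ep\rho\le|\ell|\le2\ep\rho$ in a nodal corner, $\psi_V$ is then dominated by $\ep_1\eta$. In each part of a corner one of the weights present is at least $c\rho$, and all of them are at most $C\rho$. This proves \eqref{patch}.
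\end{proof}

\section{The case of a closed chain}
Suppose that $\cP$ holds, that $L$ is not a center, and that a chain is a closed curve. Then $S=\{0\}$. At each corner, in the positive direction, the constant $\sigma$ in $\ell$ is multiplied by a number with nonnegative imaginary part. By Lemma \ref{tree}, each such number occurs as often as its inverse. So all angles are $0$, and $\ell$ can be taken positive and single valued up to $O(1)$.

Cut along a transversal $\Sigma$ to a side, away from the interior curves. Continue once around the first integral $W$ that equals $w=\eta$ on $\Sigma$. It returns as $P(w)$, where $P$ is a Dulac map with expansion $w+c_0+\cdots$. Each level curve of $\Re W$ joins the two copies of $\Sigma$.

The expansion of $P$ is not $w$. If $J\not\equiv0$, then $\Im W$ increases along these level curves, and by at least $e^{-Cw}$ in all. Hence the expansion is not even real. If $J\equiv0$, then $P$ is, up to inversion, the return map of a real analytic cycle of hyperbolic saddles, and it is not the identity. By Ilyashenko's quasianalyticity theorem for such cycles \cite[\S24]{IY}, neither is its expansion.

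\begin{lemma}\label{abel}
There is a series $\widehat v=c_0+\sum q_j(w)e^{-\nu_jw}$, with polynomial $q_j$ and the same leading term as $P(w)-w$, with the following property. Given $N$, if $v$ is a long enough partial sum and $T'=1/v$, then
\[
T\circ P=T+1+O(e^{-N\Re w})
\]
in horizontal half-strips. If $J\not\equiv0$, then $\widehat v$ is not real.
\end{lemma}

\begin{proof}
If $c_0=0$, composition with $P$ is unipotent on truncated series, and its logarithm is a derivation $\widehat v\,\pa_w$. If $c_0\ne0$, the equation $\widehat T\circ P=\widehat T+1$ can be solved term by term with $\widehat T=w/c_0+\cdots$, because $q\mapsto e^{-\nu c_0}q(\cdot+c_0)-q$ maps the polynomials onto themselves. Put $\widehat v=1/\widehat T'$. In both cases $P$ is formally the time one map of $\widehat v\,\pa_w$, and the assertions follow.
\end{proof}

\begin{theorem}\label{closed}
Suppose that $J\not\equiv0$, that $\cP$ holds, and that a chain is a closed curve. Then $\|\phi\|_j$ is controlled for every $j$.
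\end{theorem}

\begin{proof}
On the real axis, $q=\Im T'$ is asymptotic to a nonzero multiple of $w^je^{\nu w}$, where $j\in\mathbb Z$ and $\nu\in\R$ do not depend on $N$ for $N$ large. The exponents $C$ below do not depend on $N$ or $s$. Joining $T(W)+1$ and $T(P(W))$ by a cutoff near $\Sigma$, we get a map $\tau$ into $\C/\mathbb Z$ with
\[
L\tau=\mu L\overline\tau,\qquad \mu=O(e^{(C-N)\ell}).
\]

We claim that $\Im\tau=\Im T(r)$ for a real $r=\ell+O(1)$. Indeed, $W$ lies on a vertical segment of length $O(|v(w)|)$ from a real point $w$ to a point $P(w')$, where $w'=w+O(1)$ is real. The argument of $v$ has a limit. If the limit is $0$ or $\pi$, then $\Im T$ is monotone on the segment. So $\Im\tau$ lies between $\Im T(w)$ and $\Im T(w')$, up to $O(e^{-Nw})$. Otherwise $|q|\ge c$ and $\Im\tau=\Im T(w)+O(1)$. The claim follows in both cases.

Write $\tau=t+T(r)$ with $t\in\R/\mathbb Z$. For large $r$, the map $(r,t)$ is a proper local homeomorphism of degree one onto a half-cylinder, hence a homeomorphism. Its Jacobian lies between $h^C|J|$ and $h^{-C}|J|$ in absolute value. Since $\phi\vartheta$ is a multiple of $d\tau-\mu\,d\overline\tau$, we can write
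\[
\phi\vartheta=F\,\big(dt+(T'+\mu_1)dr\big),\qquad d(\phi\vartheta)=g\,dr\wedge dt,
\]
with $\mu_1=O(e^{(C-N)r})$. The interior curves are noncharacteristic. Subtracting from $\phi$ a truncated formal solution of the Cauchy problem along them, whose norms are all controlled, we may assume that $\tL\phi$ vanishes on them to high order. Then all $L^2$ norms of $e^{sr}g$ on the cylinder are controlled. By Proposition \ref{base}, this remains true if we cut $F$ off to $r>r_0$.

The Fourier coefficients in $t$ satisfy
\[
F_n'-2\pi inT'F_n=G_n:=g_n+2\pi in(\mu_1F)_n .
\]
Put $\kappa=s-2\pi nq$. For a real function $M(r)$ with $|M|\le1$, integration of $(Me^{2sr}|F_n|^2)'$ gives
\begin{equation}\label{mode}
\int(M\kappa+M'/2)\,e^{2sr}|F_n|^2dr\le\int e^{2sr}|F_n||G_n|\,dr .
\end{equation}
Take $s\ge2$, and $s\notin2\pi q(\infty)\mathbb Z$ if $q(\infty)$ is finite. Take $r_0$ large. If $q\to0$ and $nq>0$, then $\kappa'\ge c|nq|/r$, and we choose $M=\kappa/\sqrt{1+\kappa^2}$. In all other cases $\kappa$ has constant sign and $|\kappa|\ge c(1+|nq|)$, and we choose $M=\operatorname{sign}\kappa$. In every case
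\[
M\kappa+M'/2\ge c_s(1+|nq|)/r\ge c_s'(1+|n|)e^{-Cr}.
\]
By \eqref{mode} and Parseval's formula, with $L^2$ norms on the cylinder,
\[
\|e^{(s-C)r}F\|\le C_s\big(\|e^{(s+C)r}g\|+\|e^{(s+C)r}\mu_1F\|\big).
\]
The last term is absorbed if $N$ and $r_0$ are large. Hence $\||J|^{1/2}h^{-s}\phi\|$ is controlled for every $s$, and Lemma \ref{fold} applies.
\end{proof}

\section{Essentially real vector fields}
When $J\equiv0$, conditions $\cP$ and $\cB$ always hold, and $\cA$ says that no chain has two gates.

\begin{theorem}\label{real}
Suppose that $L$ is essentially real, is not a center, and satisfies $\cA$. If $U$ is small, then $\|\phi\|_j$ is controlled for every $j$.
\end{theorem}

\begin{proof}
Call a boundary point \emph{good} if it has a neighborhood on which $\sup h^{-s}|\pa^j\phi|$ is controlled for all $s$ and $j$. We show that all boundary points are good; the theorem follows on shrinking $U$. By integration along orbits, if one interior point of an invariant side is good, then all are. The outer ends of nonexceptional sides are good, since $\phi$ vanishes outside $U$.

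Near a corner or a free side, write $\phi\vartheta=v\,(d\xi+a\,d\eta)$. The vector $\Phi$ of derivatives of $v$ in $\xi,\eta$ up to a given order satisfies $|\cL\Phi|\le C|\Phi|+G$, where $\sup h^{-s}G$ is controlled for every $s$. Follow an orbit from $p$ with $\eta$ increasing. Since $a$ is bounded, each later point $p'$ satisfies
\[
\rho(p)+\eta(p')-\eta(p)\le C\rho(p').
\]
So Gronwall's inequality gives control at $p$, provided the orbit stays in the chart forever, and thus leaves the support of $\phi$, or else reaches a region where control is known. The first alternative shows that nodal corners and closed free sides are good. The second shows that a corner of angle $0$ is good if its side $\{y=0\}$ is good. For $k=0$ either side may play this role.

Thus a chain is good if it ends at an outer end, a free side or a nodal corner. It is also good if it ends with the strong side of a gate of a good chain. Start from a chain that is not closed. By $\cA$, one of its ends is not a gate of its own. If that end is the gate of the next chain, pass to the other end of the next chain, and continue. If this never stopped, we would go around the whole boundary and cross all saddle-nodes from the strong to the weak side, contrary to Lemma \ref{tree}. So the process stops at a good chain, and the original chain is good.

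It remains to treat a closed chain. Use the notation of section 5, with the direction chosen so that $P(w)>w$. On the cut surface, solve $\tL\phi_1=\tL\phi$ with $\phi_1=0$ on the first copy of $\Sigma$. The argument above controls $\phi_1$. Let $\beta$ be the pullback of $\phi_1\vartheta$ to the second copy, and $\omega$ the pullback of $\phi\vartheta$ to $\Sigma$. Since $(\phi-\phi_1)\vartheta$ is closed, $\omega-P^*\omega=\beta$, and so
\[
\omega=\sum_{n\ge0}(P^n)^*\beta .
\]
We have $cw\le T\le e^{Cw}$. In the variable $T$, the map $P$ is $T+1+O(T^{-2})$, with as many derivatives as we wish if $N$ is large. Its iterates therefore have uniformly bounded derivatives. The derivatives of $\beta$ are $O(T^{-2}e^{-sw})$ for every $s$, with controlled constants. Hence those of $\omega$ are $O(e^{-sw})$, with controlled constants, and the chain is good.
\end{proof}

\section{The equation $Lu=f$ with $f$ a distribution}
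We now remove the restriction that $\phi$ vanish near $S$.

\begin{lemma}\label{ode}
Let $x^nb(x)$ be smooth on $[0,x_0]$ for some $n\ge1$, and let $s$ be large. If $g$ is continuous and $O(x^s)$, then $v'+bv=g$ has a solution on $(0,x_0]$ with $\sup x^{-s}|v|\le C\sup x^{-s}|g|$. Any solution with compact support in $(0,x_0)$ satisfies this bound.
\end{lemma}

\begin{proof}
The function $x^{-s}v$ solves the equation with coefficient $b+s/x$. For all but at most one $s$, the function $x^n\Re b+sx^{n-1}$ is not flat at $0$, so it has constant sign for small $x>0$. Integrate from $0$ if the sign is positive, and from $x_0$ if it is negative.
\end{proof}

\begin{lemma}\label{jets}
Given $n$, each $\phi\in\cc(U\setminus\{0\})$ can be written $\phi'+\phi''$, where all norms $\|\phi'\|_j$ are controlled and $\phi''$ vanishes to order $n$ on $S$. Both terms are test functions in a slightly larger punctured disc.
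\end{lemma}

\begin{proof}
Lift a half-branch of $S$ to $\{y=0,\ x>0\}$, where $\{x=0\}$ is exceptional. Up to powers of $x$ and units, $\tL\phi$ becomes $\operatorname{div}(v\widetilde L)$, with $v=y^m\phi\circ\pi$. Here $m>0$ exactly when the branch lies in $\cZ$. If the branch is free, then $v$ vanishes on it, and the equation expresses the Taylor coefficients $v_j(x)$ of $v$ in $y$ through those of $\tL\phi$. If it is invariant, the $v_j$ satisfy a triangular system of equations as in Lemma \ref{ode}. In both cases $\sup x^{-s}|\pa_x^iv_j|$ is controlled for all $s,i,j$. Let $\phi'$ be the sum, over the half-branches, of the Taylor polynomials of $\phi\circ\pi$ in $y$, multiplied by cutoffs in $y$.
\end{proof}

\begin{theorem}\label{main}
Let $L\not\equiv0$ be a complex vector field with real analytic coefficients near $0\in\R^2$, with $L(0)=0$. The equation $Lu=f$ has a distribution solution near $0$ for every distribution $f$ if and only if $L$ satisfies $\cP$, $\cA$ and $\cB$, and is not a center.
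\end{theorem}

\begin{proof}
Necessity is Theorem \ref{nec}. Assume the conditions. By Theorems \ref{open}, \ref{closed} and \ref{real}, for each $j$ there are $C$ and $N$ such that
\begin{equation}\label{est}
\|\phi\|_j\le C\|\tL\phi\|_N
\end{equation}
for $\phi\in\cc(U\setminus S)$. For large $n$, \eqref{est} extends by approximation to the functions $\phi''$ of Lemma \ref{jets}. After shrinking $U$, it therefore holds for all $\phi\in\cc(U\setminus\{0\})$. By the Hahn--Banach theorem, every compactly supported distribution equals $Lu+T$ in $U$, with $T$ supported at $0$. It remains to solve $Lu=T$.

First we note that, if $U$ is small, a smooth solution of $\tL\phi=0$ supported in $\overline U$ is flat at $0$. If $S\ne\{0\}$, the equations in Lemma \ref{jets}, integrated from the outer end, show that $\phi$ is flat along a half-branch. If $S=\{0\}$ and $J\not\equiv0$, then $\phi$ is analytic in each of the sectors where $J\ne0$, and so vanishes. If $S=\{0\}$ and $J\equiv0$, the proof of Theorem \ref{real} provides a free side, a nodal corner, or a return map without fixed points. So some orbit tends to $0$. Take $U$ so small that this orbit leaves $\overline U$. Then $\phi$ vanishes near the orbit, and is again flat at $0$.

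Let $\mathcal R$ be the space of distributions supported at $0$ that are of the form $Lu$ in $U$. Suppose that it does not contain all distributions supported at $0$. Then a nonzero formal power series annihilates $\mathcal R$. By Borel's theorem, it is the Taylor series of some $\phi\in\cc(U)$. If a distribution $u$ annihilates $\tL\,\cc(U\setminus\{0\})$, then $Lu|_U\in\mathcal R$, and so $\langle u,\tL\phi\rangle=0$. By the Hahn--Banach theorem, $\tL\phi=\lim\tL\phi_n$ in $C^\infty$, with $\phi_n\in\cc(U\setminus\{0\})$. By \eqref{est}, the $\phi_n$ converge in $C^\infty$ to a function $\phi_\infty$ that is flat at $0$. Since $\tL(\phi-\phi_\infty)=0$, the function $\phi$ is flat at $0$ as well. This is a contradiction.
\end{proof}

\begin{corollary}
Suppose that no saddle-node appears at a real point in the reduction of $L$. The following are equivalent:
\begin{itemize}
\item[(a)] $Lu=f$ has a distribution solution near $0$ for every smooth $f$;
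\item[(b)] $L$ is solvable;
\item[(c)] $L$ satisfies $\cP$ and is not a center.
\end{itemize}
\end{corollary}

\begin{proof}
There are no gates, so (c) implies (b). Clearly (b) implies (a). The first paragraph of the proof of Theorem \ref{nec} shows that (a) implies (c).
\end{proof}

The corollary applies whenever the lowest homogeneous part of $L$ is nowhere parallel to the radial field in $\R^2\setminus\{0\}$, since the first blow-up then leaves no real zero. In particular, for the polynomial fields of \cite{Me} that satisfy $\cP$, no compatibility condition on $f$ is needed.

\section{The equation $Lu=f$ with $f$ smooth}

\begin{theorem}\label{smooth}
Suppose that $0$ is an isolated zero of $L$ and that $L\wedge\overline L\not\equiv0$. The smooth germs $f$ for which $Lu=f$ has a distribution solution near $0$ form a subspace of finite codimension if and only if $L$ satisfies $\cP$.
\end{theorem}

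\begin{proof}
If $\cP$ fails, split the series $\sum c_nf_n$ in the proof of Theorem \ref{nec} into infinitely many disjoint infinite subseries. No nontrivial linear combination of their sums is of the form $Lu$.

Assume $\cP$. By Proposition \ref{base} and Lemma \ref{jets}, there are $m$ and $N$ such that
\begin{equation}\label{weak}
\|h^m\phi\|\le C\|\tL\phi\|_N,\qquad\phi\in\cc(U\setminus\{0\}).
\end{equation}
Let $f$ vanish at $0$ to a large fixed order. All half-branches of $S$ are invariant. Along each of them, in the coordinates of Lemma \ref{jets}, the equation $Lv=f+O(y^m)$ for $v=\sum_{j<m}v_j(x)y^j$ is a finite triangular system. By Lemma \ref{ode} it has a solution vanishing to high order at $x=0$. Using cutoffs in $y$, we obtain a bounded function $v$, smooth off $0$, with $f-Lv=O(h^m)$. By \eqref{weak} there is a distribution $u$ of order at most $N$ with $Lu=f-Lv$ in $U\setminus\{0\}$. Then $f-L(u+v)$ is supported at $0$ and has order at most $N+1$. Such distributions form a finite dimensional space.
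\end{proof}

\section{Examples}
In this section $x,y$ are the coordinates of $\R^2$.

\smallskip
\noindent{\bf 1.} Let $L$ be the field \eqref{ex}. Here $J=-(x^2+y^2)^3$, so $L$ is elliptic off $0$. We show that $Lu=1$ has no distribution solution near $0$. For $y>0$ put $t=x/y$, $\eta=-\log y$ and $\sigma=y(1+t^2)^2$. Then
\[
L=y\big[(1-ity\sigma)\pa_t-(t+iy\sigma)\pa_\eta\big].
\]
The set $\{\sigma\le c\}$ shrinks to the origin as $c\to0$. In this set the characteristic equation reads $d\eta/dt=-t+O(\sigma^2/(1+t^2))$. Integrating it up to $t=0$ gives a first integral
\[
W=\eta+t^2/2+O(\sigma^2).
\]
Let $\chi$ be equal to $1$ near $0$ and to $0$ on $[c,\infty)$, and define
\[
\phi_R\,\vartheta=\chi(\sigma)\,e^{-(W-R)^2}dW .
\]
Extended by zero, $\phi_R$ is a test function, flat at $0$. On the support of $d\chi(\sigma)$ we have $1/y\le C|W|^2$. So for each $N$, $\|\tL\phi_R\|_N$ grows at most like a power of $R$. On the other hand, $dt\wedge\vartheta=(Lt)\,dx\wedge dy$ gives
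\[
\int\phi_R\,dxdy=\pm\iint\frac{\chi(\sigma)\,e^{\eta-(W-R)^2}\,W_\eta}{1-ity\sigma}\,dt\,d\eta .
\]
Substitute $\eta=R-t^2/2+v$. By dominated convergence,
\[
e^{-R}\Big|\int\phi_R\,dxdy\Big|\longrightarrow\iint e^{-t^2/2+v-v^2}dt\,dv>0\qquad(R\to\infty).
\]
This is incompatible with $\int\phi_R=\langle u,\tL\phi_R\rangle$.

\smallskip
\noindent{\bf 2.} For $0<\alpha,\beta<\pi$, let
\[
L=(e^{i\beta}y^2-e^{-i\alpha}x^2)(x\pa_x+y\pa_y)+xy^2\pa_y .
\]
The axes are invariant and $L$ is elliptic off them, so $\cP$ holds. A first integral is $-\log|x|+e^{i\beta}y/x+e^{-i\alpha}x/y$. After one blow-up, the exceptional side of each quadrant is a chain with two gates of width $1$. Its angle is $\alpha+\beta$ if $xy>0$ and $2\pi-\alpha-\beta$ if $xy<0$. Thus $L$ is solvable if and only if $\alpha+\beta=\pi$.

\smallskip
\noindent{\bf 3.} For integers $j,k\ge1$, let
\[
L=y\pa_y-x^{k+1}(1+ix^j)\pa_x .
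\]
Conditions $\cP$ and $\cA$ hold. The gates have their weak sides on the $x$-axis, which is not thin, and their width is $1-j/k$. By $\cB$, $L$ is solvable if and only if $j<k$.

\begin{thebibliography}{99}
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.
\bibitem{BM} A. Bergamasco and A. Meziani, \emph{Solvability near the characteristic set for a class of planar vector fields of infinite type}, Ann. Inst. Fourier 55 (2005), 77--112.
\bibitem{BCH} S. Berhanu, P. Cordaro and J. Hounie, \emph{An introduction to involutive structures}, Cambridge Univ. Press, 2008.
\bibitem{DLA} F. Dumortier, J. Llibre and J. C. Art\'es, \emph{Qualitative theory of planar differential systems}, Springer, 2006.
\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, North-Holland, 1990.
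\bibitem{HKM} M. Hukuhara, T. Kimura and T. Matuda, \emph{\'Equations diff\'erentielles ordinaires du premier ordre dans le champ complexe}, Math. Soc. Japan, 1961.
\bibitem{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on analytic differential equations}, Amer. Math. Soc., 2008.
\bibitem{MR} J. Martinet and J.-P. Ramis, \emph{Probl\`emes de modules pour des \'equations diff\'erentielles non lin\'eaires du premier ordre}, Publ. Math. IH\'ES 55 (1982), 63--164.
\bibitem{Me} A. Meziani, \emph{Solvability of planar complex vector fields with homogeneous singularities}, Complex Var. Elliptic Equ. 62 (2017), 1447--1473; arXiv:1209.6613.
\bibitem{Mu} D. M\"uller, \emph{Local solvability of first order differential operators near a critical point, operators with quadratic symbols and the Heisenberg group}, Comm. Partial Differential Equations 17 (1992), 305--337.
\bibitem{NT} L. Nirenberg and F. Treves, \emph{Solvability of a first order linear partial differential equation}, Comm. Pure Appl. Math. 16 (1963), 331--351.
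\bibitem{PRT} D. Panazzolo, M. Resman and L. Teyssier, \emph{Rigidity of saddle loops}, arXiv:2112.15058.
\bibitem{PRRS} D. Peran, M. Resman, J.-P. Rolin and T. Servi, \emph{Linearization of complex hyperbolic Dulac germs}, arXiv:2109.00284.
\bibitem{Se} A. Seidenberg, \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}, Amer. J. Math. 90 (1968), 248--269.
\bibitem{T1} F. Treves, \emph{On the solvability of vector fields with real linear coefficients}, Proc. Amer. Math. Soc. 137 (2009), 4209--4218.
\bibitem{T2} F. Treves, \emph{On planar vector fields with complex linear coefficients}, preprint, 2009.
\bibitem{T3} F. Treves, \emph{On the local solvability of vector fields with critical points}, J. Inst. Math. Jussieu 10 (2011), 785--808.
\end{thebibliography}
\end{document}
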